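\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\bL}{\mathbf L}
\newcommand{\jv}{\langle v\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Boltzmann equation with expanding data]{Global solutions and a uniform in time Euler limit for the hard sphere Boltzmann equation with expanding data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hard sphere Boltzmann equation in $\R^3$ for a gas of finite mass, whose density is positive and tends to zero at infinity. The data are smooth, and may be large and far from equilibrium. We prove that adding a fast enough linear expansion produces a unique global solution, which scatters. The required expansion rate does not depend on the Knudsen number $\ep$. As $\ep\to0$, these solutions converge to a global smooth solution of the compressible Euler system, uniformly for all times after the initial layer, with the optimal rate $\ep^{1/3}$ in $L^1$. This carries the global existence mechanism of Serre and Grassin over to kinetic theory.
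\end{abstract}
\maketitle

\section{Introduction}

A monatomic gas admits two classical descriptions. At the kinetic level, the density $F(t,x,v)$ of molecules with position $x\in\R^3$ and velocity $v\in\R^3$ obeys the Boltzmann equation
\begin{equation}\label{B}
\pa_tF+v\cdot\nabla_xF=\frac1\ep Q(F,F),
\end{equation}
where $\ep>0$ is the Knudsen number. For hard spheres, the symmetric collision operator is $Q(F,G)=Q^+(F,G)-\frac12F\nu_G-\frac12G\nu_F$, with
$$
Q^+(F,G)=\int_{\R^3}\!\int_{S^2}|v-v_*|\,F(v')G(v'_*)\,d\sigma\,dv_*,\qquad
\nu_F=\int_{\R^3}|v-v_*|F(v_*)\,dv_*.
$$
Here $v',v'_*=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$, and $d\sigma$ is the uniform probability on the sphere.

At the fluid level, the density $\rho$, velocity $u$ and temperature $\theta$ obey the Euler system
\begin{equation}\label{E}
\left\{\begin{array}{l}
\pa_t\rho+\dv(\rho u)=0,\\[.5ex]
\pa_tu+u\cdot\nabla u+\nabla\theta+\theta\nabla\log\rho=0,\\[.5ex]
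\pa_t\theta+u\cdot\nabla\theta+\frac23\theta\dv u=0.
\end{array}\right.
\end{equation}
One part of Hilbert's sixth problem is to show that, when $\ep\to0$, $F$ approaches $\rho M_{u,\theta}$, where
$$M_{u,\theta}(v)=(2\pi\theta)^{-3/2}e^{-|v-u|^2/(2\theta)}.$$

This was proved for analytic data and short times by Nishida \cite{Ni} and Ukai--Asano \cite{UA}. Caflisch \cite{Ca} treated compact time intervals on which \eqref{E} has a smooth solution; see also Lachowicz \cite{La} for the initial layer, and Guo--Jang--Jiang \cite{GJJ}. The recent derivation of \eqref{E} from particle dynamics by Deng--Hani--Ma \cite{DHM} is local in time as well. All these works assume that the density is bounded from below. There are also results for planar waves, including shocks and rarefactions \cite{Yu,XZ,HWWY}. For a charged gas near a constant state, Guo and Jang \cite{GJ} reach times that grow like a negative power of $\ep$. To our knowledge, the limit has not been justified on the whole time axis for general three-dimensional flows of finite mass.

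Two obstacles stand in the way. First, smooth solutions of \eqref{E} usually break down. Second, for large data, \eqref{B} is only known to have renormalized solutions \cite{DL}. The classical global strong solutions are perturbations of equilibrium \cite{Uk}, of spatially homogeneous solutions \cite{AEP,GMM}, of vacuum \cite{IS}, or of the explicit travelling Maxwellians \cite{To,BGGL}.

Serre and Grassin \cite{S,GS,G} removed the first obstacle for flows close to an expanding solution of the Burgers equation: the expansion makes the nonlinear effects integrable in time. Had\v zi\'c and Jang \cite{HJ} obtained a counterpart with a physical vacuum boundary. Blanc, Danchin, Ducomet and Ne\v casov\'a \cite{BDDN}, whose paper is our starting point, showed that the mechanism survives a nonlocal coupling of Poisson or Helmholtz type.

Our aim is to show that it also removes the second obstacle, \emph{uniformly in the Knudsen number}, and to deduce the Euler limit for all times. In contrast with \cite{BDDN}, the nonlocal term is now the largest one in the equation. Moreover, the collision frequency tends to zero both as $|x|\to\infty$ and as $t\to\infty$. A single solution therefore contains every regime from fluid motion to free flight.

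Section \ref{s:main} contains the statements. In Section \ref{s:est} we construct an approximate solution and prove uniform estimates for the discrepancy. Existence, uniqueness and convergence are established in Section \ref{s:proof}. Three lemmas on the collision operator are proved in the appendix.

We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ for a two-sided bound. The positive constants $c$ and $C$ may vary from one occurrence to the next. For functions of $v$, the norm and scalar product of $L^2_v$ are $|\cdot|$ and $\langle\cdot,\cdot\rangle$, and
$$|f|_\pm:=|\jv^{\pm1/2}f|,\qquad |f|_a:=|e^{a|v|^2}f|\quad(a>0).$$
The space with norm $|\cdot|_a$ is $E_a$. Its subspace $E_a^0$ consists of the functions whose integrals against $1$, $v$ and $|v|^2$ vanish. The symbol $\pa^\alpha$ always denotes a derivative in $x$, and $H^\infty:=\bigcap_kH^k$.

\section{Main results}\label{s:main}

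Let $F_0(x,v)=\rho_0(x)\Phi_0(x,v)\ge0$, with $\int\Phi_0\,dv=1$. We assume:
\begin{itemize}
\item $\mathbf{(H1)}$ $\rho_0$ is positive and integrable, $\nabla\log\rho_0\in L^\infty$ and $\nabla^2\log\rho_0\in H^\infty$;
\item $\mathbf{(H2)}$ there is $a_0>0$ such that, for every $\alpha$, the function
$$x\mapsto\sup_ve^{a_0|v|^2}|\pa^\alpha(\Phi_0-M_{0,1})(x,v)|$$
belongs to $L^2\cap L^\infty$.
\end{itemize}
No smallness is required. For instance, one may take any nonnegative function in $C_c^\infty(\R^6)$ and add $\delta\langle x\rangle^{-6}M_{0,1}(v)$, with any $\delta>0$.

Given $\lambda>0$, we supplement \eqref{B} with the data
\begin{equation}\label{data}
F(0,x,v)=F_0(x,v-\lambda x).
\end{equation}
The Burgers solution issued from $\lambda x$ is $\lambda x/(1+\lambda t)$. We follow it by setting
\begin{equation}\label{cv}
\begin{gathered}
F(t,x,v)=G(s,y,p),\\
s=\frac t{1+\lambda t},\qquad y=\frac x{1+\lambda t},\qquad p=(1+\lambda t)v-\lambda x.
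\end{gathered}
\end{equation}
Such changes of variables go back to Nikol'skii \cite{Nik} in kinetic theory, and were used for \eqref{E} by Serre \cite{S}. By a \emph{global solution} we mean a distributional solution on $\R_+\times\R^6$ such that, for each $T'<1/\lambda$, one has $G\in C([0,T'];H^2(\R^3;E_a))$ for some $a>0$.

Let $u_0$ and $\theta_0$ be the mean velocity and the temperature of $\Phi_0$. The limit flows are given by the following proposition, whose second part is Serre's observation.

\begin{prop}\label{p:euler}
There is a maximal $T^*\in(0,\infty]$ such that \eqref{E} with data $(\rho_0,u_0,\theta_0)$ has a smooth solution on $[0,T^*)$ with the following properties on each $[0,T_0]$, $T_0<T^*$:
\begin{itemize}
\item $\log(\rho/\rho_0)$, $u$, $\theta$ and $1/\theta$ are bounded, together with all their derivatives;
\item $\nabla u$ and $\nabla\theta$ belong to $C^1([0,T_0];H^\infty)$.
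\end{itemize}
If $\lambda>1/T^*$, a global smooth solution of \eqref{E} is given by
$$
\rho^\lambda=\frac{\rho(s,y)}{(1+\lambda t)^3},\qquad u^\lambda=\frac{\lambda x+u(s,y)}{1+\lambda t},\qquad\theta^\lambda=\frac{\theta(s,y)}{(1+\lambda t)^2}.
$$
\end{prop}

Here is our existence result.

\begin{thm}\label{t:exist}
Assume $\mathbf{(H1)}$ and $\mathbf{(H2)}$. There is $\lambda_0$, depending only on $F_0$, such that for all $\lambda\ge\lambda_0$ and \emph{all} $\ep>0$, the problem \eqref{B}, \eqref{data} has a unique global solution $F^\ep$. It is nonnegative, and there is $F^\ep_\infty$ such that
$$F^\ep(t,x+tv,v)\to F^\ep_\infty(x,v)\quad\hbox{in }L^1(\R^6)\hbox{ as }t\to\infty.$$
The same conclusions hold for every $\lambda>1/T^*$ provided $\ep\le\ep_0(F_0,\lambda)$.
\end{thm}

\begin{rem}
Multiplying $F$ by a constant amounts to changing $\ep$. Hence, for $\ep=1$, the same $\lambda_0$ works for all the data $AF_0(x,v-\lambda x)$, $A>0$. A typical molecule undergoes about $1/(\ep\lambda)$ collisions, and this number may be arbitrarily large. The mass is finite, and so is the initial energy if $|x|^2\rho_0\in L^1$.
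\end{rem}

To describe the limit $\ep\to0$, let $M:=M_{u,\theta}$, $L_M:=-2Q(M,\cdot)$ and
\begin{equation}\label{S}
S:=-\Bigl[\Bigl(\xi\otimes\xi-\frac{|\xi|^2}3I\Bigr):\nabla u+\frac{|\xi|^2-5}{2\sqrt\theta}\,\xi\cdot\nabla\theta\Bigr]M,\qquad\xi:=\frac{v-u}{\sqrt\theta}.
\end{equation}
The operator $L_M$ is self-adjoint in $L^2(M^{-1}dv)$. It is positive definite on the orthogonal complement of its kernel, and $S$ lies in that complement.

\begin{thm}\label{t:limit}
Assume $\mathbf{(H1)}$ and $\mathbf{(H2)}$, and fix $\lambda>1/T^*$.
\begin{enumerate}
\item There is $C$ such that, for all small $\ep$ and all $t>0$,
$$
\bigl\|F^\ep(t)-\rho^\lambda M_{u^\lambda,\theta^\lambda}(t)\bigr\|_{L^1(\R^6)}\le C\bigl(\ep^{1/3}+(\ep/t)^{1/2}\bigr).
$$
The last term can be omitted if $F_0$ is a local Maxwellian.
\item Let $\rho_\ep,u_\ep,\theta_\ep$ be the density, mean velocity and temperature of $F^\ep$. For every $t_1>0$, uniformly on $[t_1,\infty)\times\R^3$,
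$$\rho_\ep/\rho^\lambda\to1,\qquad(1+t)(u_\ep-u^\lambda)\to0,\qquad\theta_\ep/\theta^\lambda\to1.$$
\item In $L^1(\R^6)$,
$$
F^\ep_\infty=\rho M+\Gamma(4/3)\Bigl(\frac{3\ep\rho^2}{\lambda^2}\Bigr)^{1/3}L_M^{-1/3}S+o(\ep^{1/3}),
$$
where the right-hand side is evaluated at $(1/\lambda,\,v/\lambda,\,v-\lambda x)$. In particular, the exponent $1/3$ in (1) is optimal unless $u(1/\lambda,\cdot)$ and $\theta(1/\lambda,\cdot)$ are both constant.
\end{enumerate}
\end{thm}

The exponent $1/3$ appears because collisions cease to maintain equilibrium at times of order $\ep^{-1/3}$. This freezing of an expanding gas is known from formal asymptotics \cite{HW}. Note that $\mathbf{(H1)}$ allows vacuum only at infinity: compactly supported densities are not covered.

Let us compare our method with that of \cite{Ca}. The Hilbert expansion used there proceeds in inverse powers of the collision frequency, so it is not uniform in our setting. We use instead two correctors that solve relaxation equations. We keep Caflisch's splitting of the remainder into two parts with different Gaussian weights, in a form close to the factorization of \cite{Mo,GMM}. We also use a decreasing Gaussian exponent as in \cite{UA}, and Kato's adiabatic connection \cite{K1}. The new point is a choice of weights that makes the energy estimate uniform over all values of the collision frequency.

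\section{Estimates independent of the Knudsen number}\label{s:est}

We first reduce the problem to a bounded time interval. We then estimate an approximate solution, and finally the linearized equation for the discrepancy.

\subsection{The Euler system and the change of variables}

Let us prove Proposition \ref{p:euler}. By $\mathbf{(H2)}$, $u_0$ and $\theta_0-1$ are in $H^\infty$. Since $\Phi_0$ is bounded and has unit mass, $\inf\theta_0>0$.

In the unknown $U=(\log(\rho/\rho_0),u,\theta)$, System \eqref{E} is symmetrized by ${\rm diag}(\theta,1,1,1,\frac3{2\theta})$. Its only terms of order zero are $u\cdot\nabla\log\rho_0$ and $\theta\nabla\log\rho_0$. Kato's theorem in uniformly local Sobolev spaces \cite{K2} thus gives a local solution, bounded with all its derivatives. Next, $\nabla U$ solves a linear symmetrizable system with smooth bounded coefficients. Its data and source are in $H^\infty$, by $\mathbf{(H1)}$. Hence $\nabla U\in C^1([0,T_0];H^\infty)$.

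The map $(x,v)\mapsto(y,p)$ in \eqref{cv} preserves Lebesgue measure, and
$$
(\pa_t+v\cdot\nabla_x)F=\frac{(\pa_s+p\cdot\nabla_y)G}{(1+\lambda t)^2},\qquad Q(F,F)=\frac{Q(G,G)}{(1+\lambda t)^4}.
$$
Furthermore, $G=\rho M$ corresponds to $F=\rho^\lambda M_{u^\lambda,\theta^\lambda}$. System \eqref{E} says exactly that the transport derivative of the local Maxwellian has zero mass, momentum and energy. This property is preserved by the first identity above, and the proposition follows.\qed

\medbreak
Since $(1+\lambda t)^{-1}=1-\lambda s$, we are left with a problem on $[0,T]$, where $T:=1/\lambda$. \emph{From now on we write $(t,x,v)$ for $(s,y,p)$}, unless otherwise stated. With $\cT:=\pa_t+v\cdot\nabla_x$, the problem reads
\begin{equation}\label{G}
\cT G=k(t)Q(G,G),\quad G(0)=F_0,\qquad k:=\frac{r^2}\ep,\quad r:=1-\frac tT.
\end{equation}
We fix $T_0<T^*$ and assume $T\le T_0$. Unless otherwise stated, \emph{constants depend on $F_0$ and $T_0$, but not on $\ep$ or $T$}. Set
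$$
\kappa:=k\rho,\qquad\kappa_0:=\frac{\rho_0}\ep,\qquad\tau(t,x):=\int_0^t\kappa\,dt',\qquad\tau_0(t,x):=\rho_0\int_0^tk\,dt'.
$$
By $\mathbf{(H1)}$, $\rho_0$ is bounded. By Proposition \ref{p:euler}, $\rho\approx\rho_0$ and all derivatives of $\rho$ are $O(\rho_0)$. Since $k$ is nonincreasing, we have
\begin{equation}\label{kappa}
\kappa\approx\kappa_0r^2,\qquad|\pa^\alpha\kappa|\lesssim\kappa,\qquad\tau_0\ge k\rho_0t,\qquad\tau_0\ge\kappa_0t/3.
\end{equation}
The pair $(u,\theta)$ stays in a compact convex set $K\subset\R^3\times(0,\infty)$. We fix $\bar a\in(0,a_0)$ such that $\sqrt{M_{u,\theta}}$ and all its derivatives in $(u,\theta)$ are $O(e^{-\bar a|v|^2})$ on $K$.

\subsection{The approximate solution}

Let $M_0:=M|_{t=0}$ and
$$
\Sigma(x):=\sum_{|\alpha|\le3}\Bigl(\sup_{t\le T_0}|\pa^\alpha\nabla(u,\theta)(t,x)|+|\pa^\alpha(\Phi_0-M_0)(x,\cdot)|_{\bar a}\Bigr).
$$
This function is in $L^2\cap L^\infty$. It is also Lipschitz, so it tends to zero at infinity.

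A direct computation from \eqref{E} gives $\cT(\rho M)=-\rho S$. For $|\alpha|\le3$ we have $\pa^\alpha S\in E^0_{\bar a}$ and $|\pa^\alpha S|_{\bar a}\lesssim\Sigma$.

Let $\Phi(\cdot,x,\cdot)$ be the solution of the spatially homogeneous equation $\pa_\tau\Phi=Q(\Phi,\Phi)$ with data $\Phi_0(x,\cdot)$. We define
\begin{gather*}
g_0:=\Phi(\tau_0(t,x),x,v)-M_0,\qquad
g_1:=\int_0^te^{-(\tau(t)-\tau(t'))L_{M(t)}}S(t')\,dt',\\
G_{app}:=\rho M+\rho_0g_0+\rho g_1,\qquad
\cR:=kQ(G_{app},G_{app})-\cT G_{app}.
\end{gather*}
Note that $G_{app}(0)=F_0$. The size of $g_1$ is governed by
$$
m:=\min\Bigl\{T,\ \Bigl(\frac{T^2}{\kappa_0}\Bigr)^{1/3},\ \frac1{\kappa_0r^2}\Bigr\},\qquad\hbox{which satisfies }\ \kappa m\lesssim1.
$$

\begin{prop}\label{p:app}
There is $b\in(0,\bar a)$ such that $g_0$ and $g_1$ take values in $E_b^0$, and
\begin{align}
|\pa^\alpha g_0|_b\lesssim\Sigma e^{-c\tau_0},\qquad|\pa^\alpha g_1|_b&\lesssim\Sigma m&&(|\alpha|\le3),\label{g01}\\
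|\pa^\alpha\cR|_b&\lesssim\rho_0\Sigma\,(e^{-c\tau_0}+m)&&(|\alpha|\le2).\label{res}
\end{align}
\end{prop}

\begin{proof}
We lower $b$ and $c$ finitely many times during the proof. The bound for $g_0$ follows from Lemma \ref{l:hom} and $|\pa^\alpha\tau_0|\lesssim\tau_0$.

Similarly, the $x$-derivatives of $\tau(t)-\tau(t')$ are $O(\tau(t)-\tau(t'))$. So Lemma \ref{l:sg} gives
$$|\pa^\alpha g_1|_b\lesssim\Sigma\int_0^te^{-c(\tau(t)-\tau(t'))}\,dt'.$$
This is $O(\Sigma m)$, because
\begin{equation}\label{dtau}
\tau(t)-\tau(t')\gtrsim\kappa_0\bigl(r^2(t-t')+T^{-2}(t-t')^3\bigr).
\end{equation}

Next, $\pa_tg_1+\kappa L_Mg_1=S+\tilde g_1$, where $\tilde g_1$ is the term in which $\pa_t$ falls on the parameters of $M(t)$. By Lemma \ref{l:sg}, it obeys the same bounds as $g_1$. We also have $\pa_tg_0=k\rho_0Q(2M_0+g_0,g_0)$. Therefore
\begin{multline*}
\cR=2k\rho_0Q(\rho M-\rho_0M_0,g_0)+\kappa Q(2\rho_0g_0+\rho g_1,g_1)\\
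-v\cdot\nabla_x(\rho_0g_0+\rho g_1)-\rho\tilde g_1-(\pa_t\rho)g_1.
\end{multline*}
The function $\rho M-\rho_0M_0$ and its $x$-derivatives are $O(t\rho_0)$ in $E_{\bar a}$. By \eqref{kappa} and \eqref{loss}, the first term and its derivatives are thus $O(\rho_0\Sigma\tau_0e^{-c\tau_0})$. The other terms are bounded using \eqref{g01}, \eqref{loss} and $\kappa m\lesssim1$.
\end{proof}

\subsection{Estimates for the discrepancy}

We look for $G$ in the form
$$G=G_{app}+\beta h,\qquad\beta(x):=\rho_0(1+\kappa_0)^{-1/2}.$$
All derivatives of $\log\beta$ of positive order are bounded, and
\begin{equation}\label{beta}
\beta\le\min\bigl(\rho_0,\sqrt{\ep\rho_0}\bigr),\qquad|\pa^\alpha(k\beta)|\lesssim\sqrt\kappa.
\end{equation}
With $g:=(\rho_0/\rho)g_0+g_1$, Equation \eqref{G} becomes
\begin{equation}\label{h}
\cT h+(v\cdot\nabla\log\beta)h+\kappa L_Mh=2\kappa Q(g,h)+k\beta Q(h,h)+\cR/\beta,
\end{equation}
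with $h(0)=0$. We split
$$
h=\sqrt M f+Nq,\qquad N:=e^{-(b/2-\delta t)|v|^2},\qquad\delta:=\frac b{4T_0}.
$$
Let $\bL f:=M^{-1/2}L_M(\sqrt Mf)$ and $\bL_Nq:=N^{-1}L_M(Nq)$. The functions
$$
R:=\sqrt M/N\quad\hbox{and}\quad V:=N^{-1}\bigl(|v|^2-v\cdot\nabla\log\beta-\cT\bigr)\sqrt M,
$$
as well as their $x$-derivatives, are bounded by a fixed Gaussian in $v$. Let $\Lambda$ and $\chi$ be the constant and the velocity cut-off of \eqref{coer}. We consider the linear system, with zero initial data,
\begin{equation}\label{sys}
\left\{\begin{array}{l}
\cT f+|v|^2f+\kappa\bL f=\Lambda\kappa\chi R^{-1}q+Y,\\[1ex]
\cT q+(\delta|v|^2+v\cdot\nabla\log\beta)q+\kappa(\bL_N+\Lambda\chi)q\\[.5ex]
\hspace{3cm}=2\kappa N^{-1}Q\bigl(g,N(q+Rf)\bigr)+Vf+Z+Z_0.
\end{array}\right.
\end{equation}
Multiply the first equation by $\sqrt M$, the second by $N$, and add. This gives exactly \eqref{h} when, in the notation \eqref{defB} of the appendix,
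\begin{equation}\label{YZ}
Y=k\beta\,\cB[\sqrt M](f,f),\qquad Z=k\beta\,\cB[N](q,q+2Rf),\qquad Z_0=\frac{\cR}{\beta N}.
\end{equation}

Let $P$ be the orthogonal projector of $L^2_v$ onto $\sqrt M\,{\rm span}(1,v,|v|^2)$. We write $[f]^2:=\sum_{|\alpha|\le2}|\pa^\alpha f|^2$, define $[f]_\pm$ in the same way, and set
$$
\|(f,q)\|_X^2:=\sup_{t\le T}\int\bigl([f]^2+[q]^2\bigr)dx+\int_0^T\!\!\int\bigl([f]_+^2+(1+\kappa)[q]_+^2\bigr)dx\,dt.
$$
Finally, for a constant $\tau_*\ge1$ to be chosen, we introduce the weights
$$
z:=r^{-1/2},\qquad\zeta:=(\tau_*+\tau_0)^{-2},\qquad\frac1w:=\frac z{z+\kappa}+\zeta.
$$
Thus $\frac12\le w\le1+\kappa$. The weight $\zeta$ accounts for the initial layer, and $z$ for the loss of collisions near $t=T$.

\begin{prop}\label{p:lin}
One can choose $\tau_*$, independently of $\ep$ and $T$, so that whenever $PY=0$, the solution of \eqref{sys} satisfies
$$
\|(f,q)\|_X^2\lesssim\int_0^T\!\!\int\mathfrak s\,dx\,dt,\qquad\mathfrak s:=\frac{[Y]_-^2}\kappa+[Z]_-^2+\frac w{z+\kappa}[Z_0]^2.
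$$
\end{prop}

\begin{proof}
The regularity needed for the computations is provided by Step 1 of Section \ref{ss:ex}.

\subsubsection*{The equation for $f$}
Ordinary derivatives do not commute with $P$, and would create terms of size $\kappa|Pf|$. We use instead
$$D_i:=\pa_i+A_i,\qquad A_i:=P(\pa_iP)-(\pa_iP)P.$$
Differentiating $P^2=P$ gives $\pa_iP=P(\pa_iP)+(\pa_iP)P$ and $P(\pa_iP)P=0$. Hence $D_i$ commutes with $P$. Let $D^\alpha$ denote the product of the $D_i$ in a fixed order.

The operators $A_i$ and their derivatives have kernels bounded by a Gaussian in both velocity variables. They therefore remain bounded after multiplication by polynomials in $v$ on either side. This has two consequences:
\begin{itemize}
\item replacing $\pa^\alpha$ by $D^\alpha$ in $[f]$, $[f]_\pm$ or $[\jv f]$ gives equivalent quantities;
\item the commutator of $\cT+|v|^2$ with $D^\alpha$ has order at most $|\alpha|$ in $x$, with coefficients bounded on $L^2_v$.
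\end{itemize}

By the Leibniz rule,
$$D^\alpha(\kappa\bL f)=\kappa\bL D^\alpha f+\sum_{\gamma<\alpha}\bL_{\alpha\gamma}D^\gamma f,$$
where each $\bL_{\alpha\gamma}$ is a multiple of an iterated commutator of the $D_i$ with $\kappa\bL$. Since $\bL=(I-P)\bL(I-P)$ and $D_i$ commutes with $P$, we have $\bL_{\alpha\gamma}=(I-P)\bL_{\alpha\gamma}(I-P)$. Moreover $\bL=-2\cB[\sqrt M](\sqrt M,\cdot)$. So \eqref{tri} and \eqref{kappa} yield
\begin{equation}\label{comm}
|\langle\bL_{\alpha\gamma}D^\gamma f,D^\alpha f\rangle|\lesssim\kappa\,|(I-P)D^\gamma f|_+\,|(I-P)D^\alpha f|_+.
\end{equation}

For a small $\vartheta>0$, and with sums over $|\alpha|\le2$, put
\begin{gather*}
e_f:=\sum\vartheta^{|\alpha|}|D^\alpha f|^2,\qquad n_f:=\sum\vartheta^{|\alpha|}|\jv D^\alpha f|^2,\\
j_f:=\sum\vartheta^{|\alpha|}\int v\,(D^\alpha f)^2dv.
\end{gather*}
Apply $D^\alpha$ to the first equation of \eqref{sys}, take the product with $\vartheta^{|\alpha|}D^\alpha f$ in $L^2_v$, and sum. The spectral gap \eqref{gap} provides the dissipation $c\kappa\sum\vartheta^{|\alpha|}|(I-P)D^\alpha f|_+^2$. Since $|\gamma|<|\alpha|$, the terms \eqref{comm} are at most $C\sqrt\vartheta$ times this dissipation. Since $PD^\alpha Y=0$, the source only meets $(I-P)D^\alpha f$. For $\vartheta$ small we obtain
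\begin{equation}\label{ef}
\pa_te_f+\dv j_f+c\,n_f\le C\bigl(e_f+\kappa\sqrt{e_fe_q}+\kappa^{-1}[Y]_-^2\bigr).
\end{equation}
Here $e_q$, $n_q$, $j_q$ are defined like $e_f$, $n_f$, $j_f$, with $\pa^\alpha q$ in place of $D^\alpha f$.

\subsubsection*{The equation for $q$}
Set $d_q:=\sum\vartheta^{|\alpha|}|\pa^\alpha q|_+^2$. Then
$$e_q\le d_q,\qquad|j_q|\le d_q\le\sqrt{e_qn_q}.$$
We argue as above, with ordinary derivatives. Inequality \eqref{coer} provides the dissipation $c\kappa d_q$. By \eqref{tri}, the commutators with $\kappa(\bL_N+\Lambda\chi)$ contribute at most $C\sqrt\vartheta\,\kappa d_q$. We now fix $\vartheta$ so that they are absorbed.

The terms containing $v\cdot\nabla\log\beta$ are $O(d_q)$. They are absorbed by the dissipation $\delta n_q$, at the cost of $Ce_q$. The functions $\pa^\gamma(\kappa g)$ have zero mass, and \eqref{g01} gives $|\pa^\gamma(\kappa g)|_b\lesssim1+\kappa e^{-c\tau_0}$. So \eqref{zero} applies to the terms containing $g$, and we get
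\begin{multline}\label{eq}
\pa_te_q+\dv j_q+c(n_q+\kappa d_q)\\
\le C(1+\kappa e^{-c\tau_0})\bigl(e_q+\sqrt{e_fe_q}\bigr)+C[Z]_-\sqrt{d_q}+C[Z_0]\sqrt{e_q}.
\end{multline}

\subsubsection*{Combining the two inequalities}
The function $k/z$ is nonincreasing, and $-\pa_t\log\zeta\le2k\rho_0/\tau_*$. Hence, with $C$ independent of $\tau_*$,
$$\pa_t\log w\le C+C\kappa/\tau_*,\qquad|\nabla\log w|\le C.$$
Multiply \eqref{eq} by $w$ and move $w$ inside the derivatives. We fix $\tau_*$ so large that $Cw\kappa e_q/\tau_*$ is absorbed by $cw\kappa d_q$. The term $j_q\cdot\nabla w$ is absorbed by $cwn_q$, at the cost of $Cwe_q$.

Let $\ell:=z+\kappa\zeta$. Since $z\ge1$ and $\zeta\le1$,
$$1+\kappa e^{-c\tau_0}\lesssim\ell\le\frac{z+\kappa}w\le2\ell.$$
Consequently, the cross terms in \eqref{ef} and in $w$ times \eqref{eq} are both bounded by a multiple of
$$(z+\kappa)\sqrt{e_fe_q}\le\iota\,w(z+\kappa)e_q+\iota^{-1}\ell e_f,$$
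where $\iota>0$ is arbitrary. Using $w\le1+\kappa$, we also have
\begin{align*}
w[Z]_-\sqrt{d_q}&\le\iota\,w(1+\kappa)d_q+\iota^{-1}[Z]_-^2,\\
w[Z_0]\sqrt{e_q}&\le\iota\,w(z+\kappa)e_q+\iota^{-1}\frac w{z+\kappa}[Z_0]^2.
\end{align*}
Set $e:=e_f+we_q$, $j:=j_f+wj_q$ and $\mathfrak d:=n_f+w(n_q+\kappa d_q)$. Choosing $\iota$ small, we arrive at
$$
\pa_te+\dv j+c\,\mathfrak d\le C\ell e+C\mathfrak s,\qquad|j|\lesssim\sqrt{e\,\mathfrak d}.
$$

The coefficient $\ell$ is large in places, but its time integral is bounded at each $x$. To use this, let
$$
\psi:=C'\int_0^t(z+k\rho_0\zeta)\,dt'=C'\Bigl(2T(1-\sqrt r)+\frac1{\tau_*}-\frac1{\tau_*+\tau_0}\Bigr),
$$
with $C'$ so large that $\pa_t\psi\ge C\ell$. Both $\psi$ and $\nabla\psi$ are bounded. Multiplying by $\exp(-\psi)$ and integrating in $x$ gives
$$
\frac d{dt}\int e\exp(-\psi)\,dx+c\int\mathfrak d\,dx\le C\int(e+\mathfrak s)\,dx.
$$
Gronwall's lemma and $w\ge1/2$ complete the proof.
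\end{proof}

\section{Proving Theorems \ref{t:exist} and \ref{t:limit}}\label{s:proof}

\subsection{Existence}\label{ss:ex}

\subsubsection*{Step 1: Solving the linear system}
In this step, constants may depend on $\ep$. The equation $\cT f+\delta|v|^2f=Y$ is solved explicitly along characteristics. If $f(0)=0$ and $[Y]_-\in L^2_{t,x}$, the usual energy estimate gives
$$f\in C_tH^2_xL^2_v,\qquad\jv f\in L^2_tH^2_xL^2_v.$$
The same holds with $1$ in place of $\delta$.

By \eqref{tri}, all the other linear terms of \eqref{sys} are bounded from the norm $\|[\cdot]_+\|_{L^2_x}$ to the norm $\|[\cdot]_-\|_{L^2_x}$. Since $[f]_+^2\le[f][\jv f]$, they are small perturbations on short time intervals of a fixed length. Thus \eqref{sys} has a unique solution on $[0,T]$ in the above class. In this class, \eqref{ef} and \eqref{eq} hold in the sense of distributions, as one sees by mollifying in $x$.

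\subsubsection*{Step 2: The size of the source}
Let $Z_0$ be given by \eqref{YZ}, and put
$$\eta^2:=\int_0^T\!\!\int\frac w{z+\kappa}[Z_0]^2\,dx\,dt.$$
We claim that
\begin{equation}\label{eta}
\eta^2\lesssim\sqrt T\ \hbox{ for all }\ep>0,\qquad\lim_{\ep\to0}\eta=0\ \hbox{ for each fixed }T.
\end{equation}
By \eqref{res}, $[Z_0]^2\lesssim(1+\kappa_0)\Sigma^2(e^{-c\tau_0}+m^2)$. For the first term we use $w\le1/\zeta$, $\tau_0\ge\kappa_0t/3$ and
$$z+\kappa\gtrsim r^{-1/2}+\kappa_0r^2\gtrsim1+\kappa_0^{1/2}r^{3/4}.$$
For the second term we use $w/(z+\kappa)\le1/z$. This gives
$$
\frac w{z+\kappa}[Z_0]^2\lesssim\Sigma^2\Bigl(\bigl(1+\kappa_0^{1/2}r^{-3/4}\bigr)e^{-c\kappa_0t}+r^{1/2}(1+\kappa_0)m^2\Bigr).
$$
Interpolating between the last two entries in the definition of $m$, with exponents $3/4$ and $1/4$, yields $\kappa_0m^2\le T/r$. Hence the right-hand side is at most $C\Sigma^2t^{-1/2}r^{-3/4}$, whose integral is $O(\sqrt T)$.

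For fixed $x$ and $0<t<T$, the right-hand side tends to zero with $\ep$, since $\kappa_0\to\infty$ and $m\le1/(\kappa_0r^2)$. Dominated convergence completes the proof of \eqref{eta}.

\subsubsection*{Step 3: The fixed point}
Let $U=(f,q)$ and $\tilde U=(\tilde f,\tilde q)$ be continuous in time with values in $H^2_xL^2_v$, and of finite $X$ norm. Put
$$Y=k\beta\,\cB[\sqrt M](f,\tilde f),\qquad Z=k\beta\,\cB[N](q,\tilde q+2R\tilde f).$$
The conservation laws for $Q$ give $PY=0$.

We use \eqref{tri}, \eqref{beta}, and the embedding $H^2(\R^3)\subset L^\infty\cap W^{1,4}$ for Hilbert-valued functions. With all norms taken in $L^2_x$, we get
\begin{align*}
\|\kappa^{-1/2}[Y]_-\|&\lesssim\|[f]_+\|\,\|[\tilde f]\|+\|[f]\|\,\|[\tilde f]_+\|,\\
\|[Z]_-\|&\lesssim\|\sqrt\kappa\,[q]_+\|\bigl(\|[\tilde q]\|+\|[\tilde f]\|\bigr)+\|[q]\|\,\|\sqrt\kappa\,[\tilde q]_+\|.
\end{align*}
In the second line we also used $[R\tilde f]_+\lesssim[\tilde f]$ and $|\pa^\alpha\sqrt\kappa|\lesssim\sqrt\kappa$. Both right-hand sides are bounded in $L^2(0,T)$ by $C\|U\|_X\|\tilde U\|_X$.

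By Proposition \ref{p:lin}, the problem \eqref{sys}--\eqref{YZ} therefore has the form $U=U_0+\mathcal N(U,U)$. Here $\|U_0\|_X\lesssim\eta$, and the bilinear map $\mathcal N$ is bounded independently of $\ep$ and $T$. So there is $\eta_0=\eta_0(F_0,T_0)>0$ such that, if $\eta\le\eta_0$, the contraction principle gives a solution with $\|U\|_X\lesssim\eta$.

We obtain a solution $G=G_{app}+\beta h$ of \eqref{G} in $C([0,T];H^2_xE_{b/4})$, with
\begin{equation}\label{hb}
\sup_{t\le T}\|h(t)\|_{H^2_xE_{b/4}}\lesssim\eta.
\end{equation}
By \eqref{eta}, the condition $\eta\le\eta_0$ holds for all $\ep$ if $\lambda=1/T$ is large. For a given $\lambda>1/T^*$, we take $T_0=T$, and the condition holds for small $\ep$.

\subsubsection*{Step 4: Positivity and scattering}
Here again constants may depend on $\ep$. Let $N_1:=N^{1/4}$. Then $|G/N_1|_+$ is bounded in $(t,x)$, and $\jv G/N_1\in L^\infty_tL^2_{x,v}$. The negative part $G_-$ of $G$ satisfies
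$$\cT G_-\le k\bigl(2Q^+(|G|,G_-)+\nu_{|G|}G_-\bigr).$$
The proof of \eqref{tri} bounds the gain and loss terms separately. Hence $n:=G_-/N_1$ obeys
\begin{equation}\label{neg}
\frac d{dt}\int|n|^2dx+\frac\delta2\int|vn|^2dx\le C\int|n|_+^2dx\le\frac\delta2\int|vn|^2dx+C\int|n|^2dx.
\end{equation}
Since $n(0)=0$, we conclude that $G\ge0$.

As $\rho_0\in L^1$ and $\beta\le\rho_0$, we also have $G\in C([0,T];L^1(\R^6))$. In the original variables, \eqref{cv} reads
$$F^\ep(t,x+tv,v)=G\bigl(s,\,x+s(v-\lambda x),\,v-\lambda x\bigr).$$
When $t\to\infty$, that is $s\to T$, this converges in $L^1$ to
\begin{equation}\label{Finf}
F^\ep_\infty(x,v)=G(T,\,v/\lambda,\,v-\lambda x).
\end{equation}

\subsection{Uniqueness}

Let $G_1$ and $G_2$ be two solutions in $C([0,T'];H^2_xE_a)$ with the same data. Let $N_1$ be a positive power of $N$ whose Gaussian exponent stays below $a/2$. Then $n:=(G_1-G_2)/N_1$ solves, for some $\delta_1>0$,
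$$\cT n+\delta_1|v|^2n=k\,\cB[N_1]\bigl((G_1+G_2)/N_1,\,n\bigr).$$
By \eqref{tri}, it satisfies an inequality of the form \eqref{neg}. Thus $n=0$, and Theorem \ref{t:exist} is proved.\qed

\subsection{The Euler limit}

We now prove Theorem \ref{t:limit}, with $T=T_0=1/\lambda$ fixed. Recall that
$$G-\rho M=\rho_0g_0+\rho g_1+\beta h.$$
We use \eqref{g01}, \eqref{beta}, \eqref{hb} and $e^{-c\tau_0}\lesssim(\kappa_0t)^{-1/2}$. This gives
\begin{equation}\label{L1}
\begin{gathered}
\|\rho_0g_0\|_{L^1}\lesssim\Bigl(\frac\ep t\Bigr)^{1/2}\!\int\rho_0^{1/2}\Sigma\,dx,\qquad
\|\rho g_1\|_{L^1}\lesssim\ep^{1/3}\!\int\rho_0^{2/3}\Sigma\,dx,\\
\|\beta h\|_{L^1}\lesssim\ep^{1/2}\eta\,\|\rho_0\|_{L^1}^{1/2}.
\end{gathered}
\end{equation}
The integrals are finite because $\rho_0\in L^1\cap L^\infty$ and $\Sigma\in L^2$. The change of variables \eqref{cv} preserves the $L^1$ norm, and in its notation $1/s=\lambda+1/t$. Moreover, $g_0=0$ for Maxwellian data. This proves (1).

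Next, for $t\ge t_1>0$,
$$|G/\rho-M|_{b/4}\lesssim\Sigma\,(e^{-c\kappa_0t_1}+m)+\eta.$$
The first term is at most $C\Sigma(x)$, which is small for large $|x|$. On bounded sets it tends to zero uniformly with $\ep$, since $\rho_0$ is bounded from below there. Also $\eta\to0$ by \eqref{eta}. Taking moments in $v$ and returning to the original variables gives (2).

Finally, at $t=T$, the substitution $t'=T-\ep^{1/3}\varsigma$ gives
$$
\ep^{-1/3}g_1(T)=\int_0^{T\ep^{-1/3}}e^{-(\tau(T)-\tau(T-\ep^{1/3}\varsigma))L_{M(T)}}S(T-\ep^{1/3}\varsigma)\,d\varsigma.
$$
As $\ep\to0$, the difference $\tau(T)-\tau(T-\ep^{1/3}\varsigma)$ tends to $\rho(T,x)\lambda^2\varsigma^3/3$. By \eqref{dtau} and Lemma \ref{l:sg}, the integrand is bounded in $E_b$ by $C\Sigma e^{-c\rho_0\varsigma^3}$. This bound is integrable for the measure $\rho_0\,d\varsigma\,dx$. Therefore, in $L^1(\R^6)$ and with all functions taken at time $T$,
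$$
\ep^{-1/3}\rho g_1\longrightarrow\rho\int_0^\infty e^{-\rho\lambda^2\varsigma^3L_M/3}S\,d\varsigma=\Gamma(4/3)\Bigl(\frac{3\rho^2}{\lambda^2}\Bigr)^{1/3}L_M^{-1/3}S.
$$
The last equality follows from the spectral theorem. The two other terms in \eqref{L1} are $O(\ep^{1/2})$ at $t=T$, so \eqref{Finf} yields the expansion in (3).

The coefficient of $\ep^{1/3}$ vanishes only if $S(T)\equiv0$. By \eqref{S}, $\theta(T)$ is then constant and $u(T)$ is a conformal Killing field of $\R^3$. Such a field is a polynomial, hence constant since it is bounded. In all other cases, letting $t\to\infty$ in (1) shows that the rate cannot be improved.\qed

\appendix
\section{The collision operator}

For a function $\varphi$ of $v$, and with the usual notation $f'=f(v')$, $f_*=f(v_*)$, $f'_*=f(v'_*)$, we set
\begin{equation}\label{defB}
\cB[\varphi](f,g):=\iint|v-v_*|\,\varphi_*\Bigl(f'g'_*-\frac12fg_*-\frac12gf_*\Bigr)d\sigma\,dv_*.
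\end{equation}
This expression is linear in each of $\varphi$, $f$ and $g$. If $\varphi$ is a multiple of a Maxwellian, then $\varphi'\varphi'_*=\varphi\varphi_*$, and so $Q(\varphi f,\varphi g)=\varphi\,\cB[\varphi](f,g)$.

\begin{lem}\label{l:Q}
Let $0<a<b$. If $|\varphi(v)|\le e^{-a|v|^2}$, then
\begin{equation}\label{tri}
|\cB[\varphi](f,g)|_-\lesssim|f|_+|g|+|f|\,|g|_+.
\end{equation}
Furthermore,
\begin{align}
|2Q(g,h)+\nu_gh|_a&\lesssim|g|_b|h|_a,\label{K}\\
|Q(g,h)|_a&\lesssim|g|_b|h|_b,\label{loss}\\
|Q(g,h)|_a&\lesssim|g|_b|h|_a\qquad\hbox{if }\textstyle\int g\,dv=0.\label{zero}
\end{align}
The constants are uniform when $a$ stays in a compact subset of $(0,b)$.
\end{lem}

\begin{proof}
The measure $d\pi:=|v-v_*|\,d\sigma\,dv_*\,dv$ is invariant under the exchange of primed and unprimed velocities. For any test function $\phi$,
\begin{align*}
\int|\varphi_*f'g'_*\phi|\,d\pi&\le\Bigl(\int f^2g_*^2\,d\pi\Bigr)^{1/2}\Bigl(\int\varphi_*^2\phi^2\,d\pi\Bigr)^{1/2}\\
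&\lesssim\bigl(|f|_+|g|+|f||g|_+\bigr)|\phi|_+.
\end{align*}
The loss terms obey the same bound, whence \eqref{tri}.

For \eqref{K}, write $\varphi=e^{-a|v|^2}$, $\omega=e^{-(b-a)|v|^2}$, $h=\varphi\tilde h$ and $g=\varphi\omega\tilde g$. Then
$$
|\langle\varphi^{-1}Q^+(h,g),\phi\rangle|\le\Bigl(\int\varphi'_*\,\tilde h^2\,\tilde g_*^2\,d\pi\Bigr)^{1/2}\Bigl(\int\varphi_*(\omega'_*)^2\phi^2\,d\pi\Bigr)^{1/2}.
$$
The mean of a fixed Gaussian over any sphere of radius $\varrho$ is $O(\min(1,\varrho^{-2}))$. Hence
$$|v-v_*|\int\bigl(\varphi'_*+(\omega'_*)^2\bigr)\,d\sigma\lesssim1,$$
and the product above is $O(|\tilde h||\tilde g||\phi|)$. We also have $|\nu_h(v)|\lesssim\jv|h|_a$, so $|g\nu_h|_a\lesssim|g|_b|h|_a$. This proves \eqref{K}, and \eqref{loss} follows.

If $g$ has zero mass, then $\nu_g=\int(|v-v_*|-|v|)g_*\,dv_*$ is bounded by $C|g|_b$. This gives \eqref{zero}.
\end{proof}

Let $M=M_{u,\theta}$ with $(u,\theta)\in K$. We recall the classical spectral gap for hard spheres (see \cite[Chap.~7]{CIP}): $\bL$ is self-adjoint in $L^2_v$, its kernel is the range of $P$, and
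\begin{equation}\label{gap}
\langle\bL f,f\rangle\ge c\,|(I-P)f|_+^2.
\end{equation}
By translation and dilation, $c$ is uniform on $K$.

Now let $N=e^{-a|v|^2}$, with $a$ in a compact subset of $(0,\bar a]$. Since $\nu_M\gtrsim\jv$, \eqref{K} implies $\langle\bL_Nq,q\rangle\ge c|q|_+^2-C|q|^2$. So, if $\Lambda$ is large and $\chi$ is the indicator function of a large ball,
\begin{equation}\label{coer}
\langle(\bL_N+\Lambda\chi)q,q\rangle\ge c\,|q|_+^2.
\end{equation}

The next lemma follows from the factorization argument of \cite{Mo,GMM}.

\begin{lem}\label{l:sg}
For $0<a\le\bar a$, the norm of $e^{-\tau L_M}$ on $E_a^0$ is $O(e^{-c\tau})$. For $0<a<b\le\bar a$, each derivative of $e^{-\tau L_M}$ with respect to $(\tau,u,\theta)$ has norm $O(e^{-c\tau})$ from $E^0_b$ to $E^0_a$. These bounds are uniform for $(u,\theta)\in K$.
\end{lem}

\begin{proof}
By \eqref{K}, $L_M$ is a bounded perturbation of $\nu_M$ on $E_a$, so the semigroup is well defined. Let $\Pi$ be the projector onto $E_a^0$ along $M\,{\rm span}(1,v,|v|^2)$. It commutes with the semigroup. For $h\in E_a^0$, Duhamel's formula gives
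$$
e^{-\tau L_M}h=\Pi e^{-\tau(L_M+\Lambda\chi)}h+\Lambda\int_0^\tau e^{-(\tau-\tau')L_M}\,\Pi\chi\,e^{-\tau'(L_M+\Lambda\chi)}h\,d\tau'.
$$
By \eqref{coer}, $e^{-\tau(L_M+\Lambda\chi)}$ decays exponentially on $E_a$. The operator $\Pi\chi$ maps $E_a$ boundedly into the orthogonal complement of $\ker L_M$ in $L^2(M^{-1}dv)$. There $e^{-\tau L_M}$ decays exponentially, by \eqref{gap}. Since $L^2(M^{-1}dv)\subset E_a$, the first assertion follows.

Let $\pa$ be a derivative in $(u,\theta)$, and $h(\tau):=e^{-\tau L_M}h$. Then
$$(\pa_\tau+L_M)\pa h(\tau)=2Q(\pa M,h(\tau)),\qquad\pa h(0)=0.$$
The source has zero moments. By \eqref{loss}, it decays exponentially in $E_{a'}$ for any $a'<b$. Duhamel's formula then bounds $\pa h(\tau)$. Higher derivatives follow by induction, lowering the exponent slightly at each step. Derivatives in $\tau$ are read from the equation, again using \eqref{loss}.
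\end{proof}

For the initial layer we use two known results on the solution of $\pa_\tau\Phi=Q(\Phi,\Phi)$ that conserves mass, momentum and energy. Assume that $0\le\Phi(0)\le Ae^{-\bar a|v|^2}$ and $\int\Phi(0)\,dv=1$. Let $M_0$ be the Maxwellian with the same moments. Then, for all $\tau\ge0$,
\begin{equation}\label{known}
0\le\Phi(\tau,v)\le Ce^{-c|v|^2},\qquad\|\Phi(\tau)-M_0\|_{L^1_v}\le Ce^{-c\tau}.
\end{equation}
The first bound is due to Gamba, Panferov and Villani \cite{GPV}, and the second to Mouhot \cite{Mo}. The constants depend only on $A$ and $\bar a$, which control the $L^2$ norm of the data and bound the temperature from both sides.

\begin{lem}\label{l:hom}
Under $\mathbf{(H2)}$, there is $b>0$ such that $g:=\Phi(\tau,x,\cdot)-M_0(x,\cdot)$ belongs to $E^0_b$ and
$$|\pa_\tau^j\pa^\alpha g|_b\lesssim\Sigma(x)\,e^{-c\tau}\qquad\hbox{for }j+|\alpha|\le3.$$
\end{lem}

\begin{proof}
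Interpolating between the two bounds in \eqref{known} gives $|g|_{b'}\lesssim e^{-c\tau}$ for some $b'\in(0,\bar a)$, uniformly in $x$.

The difference of two solutions $\Phi$ and $\tilde\Phi$ solves $\pa_\tau h=Q(\Phi+\tilde\Phi,h)$. By \eqref{K} and $\nu_{\Phi+\tilde\Phi}\ge0$, this linear equation is well posed in $E_a$ for $a<b'$. Taking successive difference quotients shows that $g$ is smooth in $x$ with values in these spaces.

The derivatives of $g$ have zero moments and satisfy
$$(\pa_\tau+L_{M_0})\pa^\alpha g=c_\alpha Q(g,\pa^\alpha g)+J_\alpha.$$
Here $c_0=1$ and $J_0=0$. For $\alpha\ne0$, $c_\alpha=2$ and $J_\alpha$ is a linear combination of the terms
$$Q(\pa^\gamma M_0,\pa^{\alpha-\gamma}g)\ \ (0<\gamma\le\alpha),\qquad Q(\pa^\gamma g,\pa^{\alpha-\gamma}g)\ \ (0<\gamma<\alpha).$$

Fix $b'>b_0>b_1>b_2>b_3>0$. We show by induction on $|\alpha|$ that $y_\alpha:=|\pa^\alpha g|_{b_{|\alpha|}}$ is $O(\Sigma e^{-c\tau})$. The induction hypothesis, \eqref{loss} and the boundedness of $\Sigma$ give $|J_\alpha|_{b_{|\alpha|}}\lesssim\Sigma e^{-c\tau}$. After lowering $c$, Lemma \ref{l:sg} and \eqref{zero} yield
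$$
y_\alpha(\tau)\lesssim\Sigma e^{-c\tau}+\int_0^\tau e^{-c(\tau-\tau')}e^{-c\tau'}y_\alpha(\tau')\,d\tau'.
$$
Gronwall's lemma applied to $e^{c\tau}y_\alpha$ closes the induction. The derivatives in $\tau$ are then bounded in $E_b$, for any $b<b_3$, by the equation and \eqref{loss}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AEP} L. Arkeryd, R. Esposito and M. Pulvirenti. The Boltzmann equation for weakly inhomogeneous data. {\em Comm. Math. Phys.}, {\bf 111}, 1987.

\bibitem{BGGL} C. Bardos, I. M. Gamba, F. Golse and C. D. Levermore. Global solutions of the Boltzmann equation over $\R^D$ near global Maxwellians with small mass. {\em Comm. Math. Phys.}, {\bf 346}, 2016.

\bibitem{BDDN} X. Blanc, R. Danchin, B. Ducomet and \v S. Ne\v casov\'a. The global existence issue for the compressible Euler system with Poisson or Helmholtz couplings. arXiv preprint, 2019.

\bibitem{Ca} R. E. Caflisch. The fluid dynamic limit of the nonlinear Boltzmann equation. {\em Comm. Pure Appl. Math.}, {\bf 33}, 1980.

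\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti. {\em The Mathematical Theory of Dilute Gases}. Springer, 1994.

\bibitem{DHM} Y. Deng, Z. Hani and X. Ma. Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory. arXiv:2503.01800.

\bibitem{DL} R. J. DiPerna and P.-L. Lions. On the Cauchy problem for Boltzmann equations: global existence and weak stability. {\em Ann. of Math.}, {\bf 130}, 1989.

\bibitem{GPV} I. M. Gamba, V. Panferov and C. Villani. Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation. {\em Arch. Ration. Mech. Anal.}, {\bf 194}, 2009.

\bibitem{G} M. Grassin. Global smooth solutions to Euler equations for a perfect gas. {\em Indiana Univ. Math. J.}, {\bf 47}, 1998.

\bibitem{GS} M. Grassin and D. Serre. Existence de solutions globales et r\'eguli\`eres aux \'equations d'Euler pour un gaz parfait isentropique. {\em C. R. Acad. Sci. Paris, S\'erie I}, {\bf 325}, 1997.

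\bibitem{GMM} M. P. Gualdani, S. Mischler and C. Mouhot. Factorization of non-symmetric operators and exponential $H$-theorem. {\em M\'em. Soc. Math. Fr.}, {\bf 153}, 2017.

\bibitem{GJ} Y. Guo and J. Jang. Global Hilbert expansion for the Vlasov--Poisson--Boltzmann system. {\em Comm. Math. Phys.}, {\bf 299}, 2010.

\bibitem{GJJ} Y. Guo, J. Jang and N. Jiang. Local Hilbert expansion for the Boltzmann equation. {\em Kinet. Relat. Models}, {\bf 2}, 2009.

\bibitem{HJ} M. Had\v zi\'c and J. Jang. Expanding large global solutions of the equations of compressible fluid mechanics. {\em Invent. Math.}, {\bf 214}, 2018.

\bibitem{HW} B. B. Hamel and D. R. Willis. Kinetic theory of source flow expansion with application to the free jet. {\em Phys. Fluids}, {\bf 9}, 1966.

\bibitem{HWWY} F. Huang, Y. Wang, Y. Wang and T. Yang. The limit of the Boltzmann equation to the Euler equations for Riemann problems. {\em SIAM J. Math. Anal.}, {\bf 45}, 2013.

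\bibitem{IS} R. Illner and M. Shinbrot. The Boltzmann equation: global existence for a rare gas in an infinite vacuum. {\em Comm. Math. Phys.}, {\bf 95}, 1984.

\bibitem{K1} T. Kato. On the adiabatic theorem of quantum mechanics. {\em J. Phys. Soc. Japan}, {\bf 5}, 1950.

\bibitem{K2} T. Kato. The Cauchy problem for quasi-linear symmetric hyperbolic systems. {\em Arch. Ration. Mech. Anal.}, {\bf 58}, 1975.

\bibitem{La} M. Lachowicz. On the initial layer and the existence theorem for the nonlinear Boltzmann equation. {\em Math. Methods Appl. Sci.}, {\bf 9}, 1987.

\bibitem{Mo} C. Mouhot. Rate of convergence to equilibrium for the spatially homogeneous Boltzmann equation with hard potentials. {\em Comm. Math. Phys.}, {\bf 261}, 2006.

\bibitem{Nik} A. A. Nikol'skii. Three-dimensional homogeneous expansion-contraction of a rarefied gas with power-law interaction functions. {\em Dokl. Akad. Nauk SSSR}, {\bf 151}, 1963.

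\bibitem{Ni} T. Nishida. Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation. {\em Comm. Math. Phys.}, {\bf 61}, 1978.

\bibitem{S} D. Serre. Solutions classiques globales des \'equations d'Euler pour un fluide parfait compressible. {\em Ann. Inst. Fourier}, {\bf 47}, 1997.

\bibitem{To} G. Toscani. Global solution of the initial value problem for the Boltzmann equation near a local Maxwellian. {\em Arch. Ration. Mech. Anal.}, {\bf 102}, 1988.

\bibitem{Uk} S. Ukai. On the existence of global solutions of mixed problem for non-linear Boltzmann equation. {\em Proc. Japan Acad.}, {\bf 50}, 1974.

\bibitem{UA} S. Ukai and K. Asano. The Euler limit and initial layer of the nonlinear Boltzmann equation. {\em Hokkaido Math. J.}, {\bf 12}, 1983.

\bibitem{XZ} Z. Xin and H. Zeng. Convergence to rarefaction waves for the nonlinear Boltzmann equation and compressible Navier--Stokes equations. {\em J. Differential Equations}, {\bf 249}, 2010.

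\bibitem{Yu} S.-H. Yu. Hydrodynamic limits with shock waves of the Boltzmann equation. {\em Comm. Pure Appl. Math.}, {\bf 58}, 2005.

\end{thebibliography}
\end{document}
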